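# THE PLATEAU PROBLEM FOR PIECEWISE ANALYTIC CONTOURS, QUASIANALYTICITY AND FINITENESS

Claude

*Autonomous unpublished manuscript*

*2020 Mathematics Subject Classification.* 53A10, 49Q05, 30D60, 30E15, 35C20
*Keywords and phrases:* Plateau problem, least area discs, corners, quasianalytic classes, reflection principle

**Abstract**

*We prove that a piecewise real analytic Jordan curve in $\mathbb R^3$ without cusps bounds only finitely many discs of least area. For curves without corners this is a theorem of Tomi from 1973. We first continue a minimal disc around a corner by infinitely many nonlinear reflections and show that its germ lies in Ilyashenko's quasianalytic class. From this we deduce that least area discs are locally injective up to the boundary, corners included.*

## Introduction

By the work of Douglas and Radó, every rectifiable Jordan curve in $\mathbb R^3$ bounds a disc of least area (see Dierkes–Hildebrandt–Sauvigny [4]). This disc need not be unique, and it is a classical question whether there are only finitely many. Tomi [20] gave a positive answer for regular real analytic curves. He showed that otherwise the minimizers contain a closed curve along which the enclosed volume strictly increases.

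Tomi's argument needs the minimizers to be immersed up to the boundary. In the interior this is due to Osserman [19], Gulliver [8] and Alt [1], and along an analytic boundary to Gulliver–Lesley [9]. Recently Gao [7] excluded boundary branch points for all regular $C^{1,\alpha}$ curves; see also Guo [10]. Beeson [2] treats finiteness of relative minima for regular analytic curves. All these boundary results require a continuous tangent.

The finiteness problem for curves with corners goes back at least to Nitsche [18]. The closest published result is due to Jakob [12]: a polygon lying on the boundary of a convex body bounds only finitely many stable immersed minimal discs. There the straight edges allow exact Schwarz reflection, and the convex position controls the surface at the vertices. For curved edges the leading term of a minimal disc at a vertex was determined by Dziuk [6].

We consider *contours*, by which we mean Jordan curves in $\mathbb R^3$ composed of finitely many regular real analytic arcs which meet at angles in $(0,\pi]$. The edges may be curved, the contour may be knotted, and no convexity is assumed. The difficulty is that a minimal disc can wind around a vertex by more than $2\pi$. It then has overlapping sheets, and the leading term does not tell how these meet. A priori they could agree to infinite order and cross infinitely often.

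We resolve this with an idea from Kaiser's work [13] on the planar Dirichlet problem. Kaiser reflects a harmonic function repeatedly at the two sides of an analytic corner and so extends it to a large part of the Riemann surface of the logarithm. On such a domain the asymptotic expansion of Wasow [21] determines the function, by the Phragmén–Lindelöf argument of Ilyashenko [11]. This scheme carries over to the nonlinear boundary condition of the Plateau problem.

**THEOREM A**

*At every vertex of a contour, a minimal disc spanning the contour is the real part of a holomorphic map whose components lie in Ilyashenko's quasianalytic class.*

A single reflection is the one found by Lewy [15]. It requires solving a differential equation whose coefficients depend on the surface. What allows us to iterate it is that it acts on the derivative by a matrix which is almost unitary near the vertex.

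Theorem A shows that the self-intersections of the disc cannot oscillate at a vertex. They can then be removed by a surgery in the manner of [19] and [9].

**THEOREM B**

*A least area disc spanning a contour is locally injective on the closed disc. At a vertex of angle $\alpha<\pi$ the angle of the surface is $\alpha$, $2\pi-\alpha$ or $2\pi+\alpha$. At all other boundary points it is $\pi$.*

Our main result is the following.

**THEOREM C**

*Every contour bounds only finitely many discs of least area, up to reparametrization.*

We follow Böhme–Tomi [3] in viewing the minimizers as a real analytic set, and Tomi [20] in using the volume. With corners a new obstacle appears. The angle of the surface can jump within a family, and at such a jump the family might turn back, so that the volume has a maximum. We exclude this by proving that the members of a family are uniformly locally injective, which makes the exchange argument of Meeks–Yau [16] applicable. We make no claim about contours with cusps, or about the number of minimal discs which do not minimize area.

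Section 1 contains what we need about the quasianalytic class. In Section 2 we describe a minimal disc at a vertex and define its angle. Theorems A and B are proved in Section 3, and Theorem C in Section 4.

*Notation*

We write $B$ for the open unit disc and $B^+(r):=\{|z|\le r,\ \operatorname{Im}z\ge0\}$. Points of $\mathbb R^3=\mathbb C\times\mathbb R$ are written $(w,h)$, and the $h$-direction is called vertical. The dot denotes the complex bilinear scalar product on $\mathbb C^3$.

## 1. The Riemann surface of the logarithm

We introduce the quasianalytic class and prove a lemma which produces asymptotic expansions from monodromy.

*Definition 1.1*

Let $\mathbf L=\mathbb R_{>0}\times\mathbb R$ be the Riemann surface of the logarithm, with coordinates $|z|$ and $\arg z$. The map $z\mapsto\bar z$ changes the sign of the argument, and $z\mapsto e^{2\pi i}z$ adds $2\pi$ to it. We put $y^*(z):=\overline{y(\bar z)}$. An estimate holds *on sectors* if for each $K$ it holds for $|\arg z|\le K$ and small $|z|$, with constants depending on $K$.

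*Definition 1.2* (compare [13, Definitions 1.13 and 1.14])

A domain in $\mathbf L$ is *quadratic* if it contains a set $\{|z|<c\exp(-C\sqrt{|\arg z|})\}$ with $c,C>0$. A *log-power sum* is a finite sum of terms $z^\lambda p(\log z)$ with $\lambda>0$ and $p$ a polynomial.

The class $\mathcal Q$ consists of the functions $y$, holomorphic on a quadratic domain, with the following property: for each $R>0$ there is a log-power sum $y_R$ such that $y-y_R=O(|z|^R)$ on some quadratic domain. These are the members of Ilyashenko's class which vanish at $0$.

**PROPOSITION 1.3** (compare [11])

*Let $y$ be holomorphic and bounded on a quadratic domain.*

a) *If $y=O(|z|^R)$ on the ray $\arg z=0$ for all $R$, then $y=0$.*

b) *If for each $R$ there is a log-power sum $y_R$ with $y-y_R=O(|z|^R)$ on this ray, then $y\in\mathcal Q$.*

*Proof*

For large $C$ the map $\zeta\mapsto z=\exp(-\zeta-C\sqrt{\zeta+1})$ sends the half plane $\operatorname{Re}\zeta\ge0$ into the given domain. Its image contains a quadratic domain on which $\operatorname{Re}\zeta\ge-\frac12\log|z|$.

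Suppose that $y=O(|z|^R)$ on the ray. Then $ye^{R\zeta}$ is of exponential type and is bounded on the positive and on the imaginary axis. By the Phragmén–Lindelöf principle, applied in the two quadrants and then in the half plane,
$$|y|\le e^{-R\operatorname{Re}\zeta}\sup|y|.$$
This gives a). Log-power sums are bounded on a quadratic domain, so the same estimate applies to $y-y_{2R}$ and gives b). □

*Remark 1.4*

a) By Proposition 1.3 a), a nonzero $y\in\mathcal Q$ has a leading term $cz^\lambda(\log z)^m$ with $c\neq0$. In particular its zeros do not accumulate at $0$ in any sector.

b) The class $\mathcal Q$ is stable under sums, products, $y\mapsto y^*$ and $z\partial_z$. Call $\mu(z)=cz^\beta(1+\eta(z))$, with $c\in\mathbf L$, $\beta>0$ and $\eta\in\mathcal Q$, an *admissible substitution*. In the coordinate $\log z$ it is an affine map plus $o(1)$. So preimages of quadratic domains are quadratic, and substituting expansions shows $y\circ\mu\in\mathcal Q$ for $y\in\mathcal Q$.

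c) An admissible substitution has an admissible inverse. A system
$$\mu_1+y_1(\mu_2)=\nu_1,\qquad \mu_2+y_2(\mu_1)=\nu_2$$
has an admissible solution if $\nu_1,\nu_2$ are admissible with $\beta=1$ and $y_1,y_2\in\mathcal Q$ are $O(|z|^{1+\varepsilon})$. In both cases the fixed point iteration contracts on a quadratic domain and gains a fixed power of $|z|$ at each step.

**LEMMA 1.5**

*Let $y$ be holomorphic and $O(|z|^\kappa)$ on sectors, where $\kappa>0$. Let $|\omega|=1$. Suppose that $y(e^{2\pi i}z)-\omega y(z)$ is a log-power sum plus $O(|z|^R)$ on sectors. Then for every $R'<R$ the function $y$ is a log-power sum plus $O(|z|^{R'})$ on sectors.*

*Proof*

The operator $y\mapsto y(e^{2\pi i}z)-\omega y(z)$ maps each space $z^\lambda\mathbb C[\log z]$ onto itself. So we may assume that the given log-power sum is zero.

Write $\omega=e^{2\pi i\lambda}$ with $-1<\lambda\le0$. Put $Y:=z^{-\lambda}y$ and $J(z):=Y(e^{2\pi i}z)-Y(z)=O(|z|^{R-\lambda})$. For small $r$ and $0<\arg z<2\pi$ let
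$$I(z):=\frac1{2\pi i}\int_0^r\frac{J(x)}{x-z}\,dx .$$
Expanding the kernel in powers of $z/x$ shows that $I$ is a polynomial plus $O(|z|^{R'-\lambda})$. This holds up to the slit, because the path of integration can be moved.

The function $Y+I$ is bounded and has no jump, so it is holomorphic at $0$. This gives the claim for $0\le\arg z\le2\pi$; terms with nonpositive exponent are absent since $y$ decays. The difference equation carries the estimate to every sector. □

## 2. Contours and the angle of a minimal disc

We collect the classical facts that we use. Then we reduce the boundary condition at a vertex to that of two straight edges, with analytic dependence on the surface.

*Definition 2.1*

A *contour* is a Jordan curve $\Gamma\subset\mathbb R^3$ which is a finite union of compact regular real analytic arcs, the *edges*. Each edge extends analytically beyond its end points, the *vertices*. At a vertex the two outgoing tangents enclose an angle $\pi\gamma$ with $0<\gamma\le1$. Any other point of $\Gamma$ may be declared a vertex with $\gamma=1$.

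A *minimal disc* is a continuous map $X\colon\overline B\to\mathbb R^3$ which is harmonic and weakly conformal in $B$ and maps $\partial B$ homeomorphically onto $\Gamma$. Zeros of its differential are *branch points*. Let $a(\Gamma)$ be the infimum of the areas of Lipschitz discs whose boundary values run monotonically through $\Gamma$. A *least area disc* is a minimal disc of area $a(\Gamma)$.

We fix an orientation of $\Gamma$, assume that there are at least three vertices, and prescribe the preimages of three of them. Let $\mathcal M$ be the set of least area discs normalized in this way.

*Remark 2.2* (see [4, Chapter 4] and [5, Chapter 2])

a) The set $\mathcal M$ is nonempty and compact with respect to uniform convergence. Its members have no branch points in $B$, by [19], [8] and [1].

b) A minimal disc extends analytically across the interior of each edge [15].

c) Let $e^{i\theta}$ be the preimage of a vertex, which we place at the origin. We use the local coordinate $z=x+iy$ given by $\zeta=e^{i(\theta+z)}$. There are $\kappa,\delta,C>0$ such that
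$$|\nabla^lX(z)|\le C|z|^{\kappa-l}\quad\text{on }B^+(\delta),\qquad 0\le l\le4. \tag{2.1}$$
Indeed, $\Gamma$ satisfies a chord-arc condition, so the isoperimetric inequality and Morrey's lemma give a Hölder estimate. The boundary estimates for regular arcs, applied on half discs of radius $|z|/2$, then give (2.1) after decreasing $\kappa$. The constants are uniform on $\mathcal M$, and $\mathcal M$ is bounded in $C^4$ away from the vertices.

*Remark 2.3*

Let $Z$ be a continuous disc with monotone boundary values which is piecewise smooth outside finitely many points. Then its area is at least $a(\Gamma)$.

To see this, compose $Z$ with a $2$-Lipschitz map which collapses the $\rho$-balls around the images of these points and is the identity outside the $2\rho$-balls. Restore the boundary with strips of area $O(\rho^2)$, and let $\rho\to0$.

The inequality is strict if $Z$ has a *crease*, that is, an interior arc along which two smooth pieces meet with different tangent planes. Rounding off a crease decreases the area.

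*Definition 2.4*

At a vertex let $\Gamma_\pm(\xi)$ be the two edges, parametrized by arc length from the vertex, and let $T_\pm:=\Gamma_\pm'$. We choose coordinates with $T_+(0)=(1,0)$ and $T_-(0)=(e^{i\pi\gamma},0)$. The matrices
$$R_\pm(\xi):=2T_\pm(\xi)T_\pm(\xi)^t-I$$
are holomorphic involutions for small complex $\xi$, and they are rotations for real $\xi$.

Write $X(x)=\Gamma_\pm(\xi_\pm(x))$ for $\pm x>0$. Put $f:=X_x-iX_y$ and $F(z):=\int_0^zf$, so that $X=\operatorname{Re}F$. On the real axis $X_x$ is tangent and $X_y$ is normal to the edge. Hence
$$\xi_\pm'=f\cdot T_\pm(\xi_\pm),\qquad \bar f=R_\pm(\xi_\pm)f\qquad\text{for }\pm x>0. \tag{2.2}$$
We write
$$F=[P,Q,H]:=(P+Q,\,-i(P-Q),\,-2iH).$$
Then $X=(P+\bar Q,\,2\operatorname{Im}H)$, and conformality means $P'Q'=H'^2$.

Fix $\varepsilon\in(0,\kappa)$ smaller than every positive element of $\mathbb Z+\{0,\pm\gamma,\pm2\gamma\}$, for all vertices. Let $\mathcal H$ be the Hilbert space of maps $Y$ on a half disc for which $|z|^{-\varepsilon}Y$ is of Sobolev class $H^3$ in the coordinate $\log z$.

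**PROPOSITION 2.5**

*Let $X\in\mathcal H$ be harmonic and weakly conformal. Suppose that its boundary values lie on the prolonged edges and satisfy (2.2). Then on some $B^+(\delta)$*
$$f=M\,[z^{\gamma-1}p,\ z^{-\gamma}q,\ k],\qquad pq=zk^2. \tag{2.3}$$
*Here $M=I+O(|z|^\varepsilon)$ is holomorphic and continuous up to the boundary, and $p,q,k$ are real power series converging for $|z|<\delta$. Moreover:*

a) *Near a given $X$ the radius $\delta$ can be fixed. The functions $p,q,k$, and $M-I$ in the norm $\sup|z|^{-\varepsilon}|\cdot|$, are restrictions of analytic functions of $X\in\mathcal H$.*

b) *The boundary values are monotone on $(-\delta,\delta)$ if and only if $p(x)\ge0$ and $xq(x)\ge0$ there.*

*Proof*

Choose rotations $\Omega_\pm(\xi)$, analytic in $\xi$, with $\Omega_\pm(0)=I$ and $\Omega_\pm(\xi)T_\pm(\xi)=T_\pm(0)$. Consider the real algebras
$$\mathcal A_\pm:=\{M\in\mathbb C^{3\times3}\mid \overline M=R_\pm(0)MR_\pm(0)\}.$$
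Let $\chi$ be a cut-off function which equals $1$ for $|x|\le\delta$ and $0$ for $|x|\ge2\delta$. We look for $M=I+Y$, holomorphic in the upper half plane, with
$$\Omega_\pm(\chi\xi_\pm)\,M\in\mathcal A_\pm\quad\text{for }\pm x>0.$$

We work on the strip $0<\operatorname{Im}\log z<\pi$, in the Hardy space of those $Y$ for which $|z|^{-\varepsilon}Y$ has boundary values in $H^1(\mathbb R)$. Consider the map which sends $Y$ to its boundary values modulo $\mathcal A_\pm$. By Fourier transformation along the strip, it is an isomorphism onto the corresponding weighted $H^1$-spaces unless $e^{2\pi i\varepsilon}$ is an eigenvalue of conjugation by $R_-(0)R_+(0)$. These eigenvalues are $e^{2\pi il\gamma}$ with $|l|\le2$, so they are avoided by the choice of $\varepsilon$.

For small $\delta$, multiplication by $\Omega_\pm(\chi\xi_\pm)-I$ has small norm. A Neumann series therefore gives $M$, analytically in $X$. The matrix $M^tM$ has boundary values in $\mathcal A_\pm$. So, after decreasing $\delta$, we may replace $M$ by $M(M^tM)^{-1/2}$ and assume $M^tM=I$.

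Now $g:=M^{-1}f$ satisfies $g\cdot g=0$, and $\bar g=R_\pm(0)g$ for $\pm x>0$. Write $g=[g_1,g_2,g_3]$. The boundary condition says that
$$p:=z^{1-\gamma}g_1,\qquad q:=z^\gamma g_2,\qquad k:=g_3$$
are real on both half axes. They extend to the punctured disc by reflection, and to $0$ because $g=O(|z|^{\varepsilon-1})$. This gives (2.3). Their Taylor coefficients are integrals of $M^{-1}f$ over a fixed half circle, which proves a).

On the real axis $|g\cdot T_\pm(0)|=|g|/\sqrt2$. So $\xi_\pm'$ has the sign of $g\cdot T_\pm(0)$. Monotonicity thus means
$$x^{\gamma-1}p+x^{-\gamma}q\ge0\ \ (x>0),\qquad |x|^{\gamma-1}p-|x|^{-\gamma}q\ge0\ \ (x<0).$$
Together with $pq=xk^2$ this is b). □

*Definition 2.6*

Let $X$ be a minimal disc. By Proposition 2.5 b), $p$ has even order and $q$ has odd order at $0$, unless they vanish identically. We put
$$\beta:=\min\{\gamma+\operatorname{ord}p,\ 1-\gamma+\operatorname{ord}q\}\in\{\gamma,\ 2-\gamma,\ 2+\gamma,\ 4-\gamma,\dots\}$$
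and call $\pi\beta$ the *angle of $X$* at the vertex.

If necessary we replace $w$ by $\bar w$, and for $\gamma=1$ we rotate about the tangent. Then
$$P=cz^\beta(1+O(|z|^\varepsilon)),\quad c>0,\qquad Q,H=O(|z|^{\beta+\varepsilon}), \tag{2.4}$$
with the corresponding estimates for the derivatives. So near the vertex $X$ is a multivalued graph over the $w$-plane. Its gradient tends to $0$, and $\arg w$ runs from $o(1)$ to $\pi\beta+o(1)$. For $\gamma=1$ the number $\beta$ is odd, and $\beta>1$ means a boundary branch point.

## 3. Proofs of Theorem A and B

In the notation of Section 2, Theorem A reads as follows.

**THEOREM 3.1**

*Let $X$ be a minimal disc spanning a contour. At each vertex the components of $F$ extend to elements of $\mathcal Q$.*

*Proof*

**Step 1:** The map $F$ extends to a bounded holomorphic map on a quadratic domain.

Fix a small $r>0$ and let
$$S_n:=\{z\in\mathbf L\mid |z|<r,\ -n\pi\le\arg z\le(n+1)\pi\}.$$
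Suppose that $f$ has been continued to $S_n$ with $|f|\le K_n|z|^{\kappa-1}$. For $n=0$ this holds by (2.1), with $K_0$ independent of $r$.

If $K_nr^\kappa$ is below a constant depending only on $\Gamma$, then Picard iteration along rays solves
$$\xi_\pm(z)=\int_0^zf\cdot T_\pm(\xi_\pm) \tag{3.1}$$
on $S_n$. The solutions are holomorphic and satisfy $|\xi_\pm|\le CK_n|z|^\kappa$. By uniqueness they extend the functions $\xi_\pm$ in (2.2). We define
$$\begin{aligned}
f(\bar z)&:=\overline{R_+(\xi_+(z))f(z)}&&\text{for }0\le\arg z\le(n+1)\pi,\\
f(e^{2\pi i}\bar z)&:=\overline{R_-(\xi_-(z))f(z)}&&\text{for }-n\pi\le\arg z\le\pi.
\end{aligned} \tag{3.2}$$
By (2.2) and the identity theorem this continues $f$ holomorphically to $S_{n+1}$.

Since $R_\pm(0)$ is unitary, $\|R_\pm(\xi)\|\le1+C|\xi|$. Hence we can take
$$K_{n+1}=K_n(1+CK_nr^\kappa).$$
So $K_n\le2K_0$, and the process continues, as long as $n\le cr^{-\kappa}$. Letting $r$ vary, we find that $f$ is holomorphic with $|f|\le2K_0|z|^{\kappa-1}$ on a domain
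$$\{|z|<c(1+|\arg z|)^{-1/\kappa}\}.$$
This domain is quadratic, and $F=O(|z|^\kappa)$ on it.

**Step 2:** The map $F$ has an asymptotic expansion on sectors.

The two reflections in (3.2) combine to
$$f(e^{2\pi i}z)=R_-(\xi_-(e^{2\pi i}z))\,R_+(\xi_+(z))\,f(z).$$
Put $y:=zf$ and $R_0:=R_-(0)R_+(0)$. Then
$$y(e^{2\pi i}z)-R_0y(z)=E(z)y(z), \tag{3.3}$$
where $E$ is a convergent power series in $\xi_+(z)$ and $\xi_-(e^{2\pi i}z)$ without constant term.

Say that a function has an expansion to order $\nu$ if, for all $\nu'<\nu$, it is a log-power sum plus $O(|z|^{\nu'})$ on sectors. The function $y$ has one to order $\kappa$. Suppose that it has one to order $\nu$.

Each Picard step in (3.1) gains a factor $|z|^\kappa$. So $\xi_\pm$, and with them $E$, have expansions to order $\nu$. Both $E$ and $y$ are $O(|z|^\kappa)$, so $Ey$ has an expansion to order $\nu+\kappa$. We diagonalize the rotation $R_0$ and apply Lemma 1.5 to (3.3). This gives an expansion of $y$ to order $\nu+\kappa$.

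By induction and integration, $F$ has expansions to all orders. Step 1 and Proposition 1.3 b) complete the proof. □

Every point of $\Gamma$ can be declared a vertex. So Theorem B follows from Remark 2.2 a) and the next statement.

**THEOREM 3.2**

*Let $X$ be a least area disc. At every vertex $\beta<3$, and $X$ is injective on some $B^+(\delta)$.*

*Proof*

For $\beta<2$ this follows from (2.4). Let $\beta>2$.

We first describe a surgery. Let $c_1,c_2$ be simple arcs in $B^+(\delta)$ which start at $0$, are otherwise disjoint, and satisfy $X\circ c_1=X\circ c_2$. Cut the disc along both arcs. Glue the two inner banks to each other, and then the two outer banks. The result is again a disc spanning $\Gamma$, with the same area. In it the part between $c_1$ and $c_2$ has been closed up along a seam. One of the arcs may lie in the boundary; in that case we first attach a collar of zero area which is mapped into $\Gamma$.

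By Theorem 3.1 and (2.4), $P$ is an admissible substitution. Using $P$ as coordinate we have
$$Q,H\in\mathcal Q,\qquad Q,H=O(|P|^{1+\varepsilon/\beta}),\qquad \frac{dQ}{dP}=\Big(\frac{dH}{dP}\Big)^2.$$
Put
$$D(P):=H(e^{2\pi i}P)-H(P),\qquad D_1(P):=Q(e^{2\pi i}P)-Q(P).$$
Then $D,D_1\in\mathcal Q$ and
$$D_1'=\big(H'(e^{2\pi i}P)+H'(P)\big)\,D'. \tag{3.4}$$

**Case 1:** $D=0$.

Then $D_1=0$, so $Q$ and $H$ are holomorphic functions of $P$ at $0$. Fix $0<\vartheta<(\beta-2)\pi$ and perform the surgery along short pieces of the rays $\arg P=\vartheta$ and $\arg P=\vartheta+2\pi$.

The gluing is conformal. The new surface is conformally a closed disc, whose boundary has a corner of angle $(\beta-2)\pi$ at the vertex. So we obtain a least area disc. At the identified outer ends of the two arcs the coordinate $P$ is two-to-one. This is an interior branch point, contradicting Remark 2.2 a).

**Case 2:** $D\ne0$.

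By Remark 1.4 a), $D$ has a leading term $cP^\lambda(\log P)^m$, and $\lambda>1$. Let $h(w)$ be the multivalued graph function of $\operatorname{Re}F$, continued beyond the edges. Put
$$G(w):=h(e^{2\pi i}w)-h(w).$$
Passing from $P$ to $e^{2\pi i}P$ changes $\operatorname{Re}F$ by $(\overline{D_1},2\operatorname{Im}D)$. By (3.4) we have $D_1=o(D)$. Hence for $w=re^{i\vartheta}$ and bounded $\vartheta$
$$G(w)=2r^\lambda(\log r)^m\big(\operatorname{Im}(ce^{i\lambda\vartheta})+o(1)\big). \tag{3.5}$$
As a difference of two minimal graphs with small gradient, $G$ solves a linear uniformly elliptic equation. So (3.5) may be differentiated once.

The zeros of $\operatorname{Im}(ce^{i\lambda\vartheta})$ are simple. Near $0$ the zero set of $G$ therefore consists of one smooth arc in the direction of each of them. Along these arcs the two sheets are transversal.

Let $\Delta$ be the closed region in which both $w$ and $e^{2\pi i}w$ belong to the original surface. It is bounded by the projections of the two edges, in the directions $0$ and $(\beta-2)\pi$.

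**Claim:** On each side of $\Delta$ the function $G$ either vanishes identically or has no zeros near the vertex.

Write $\Gamma_+(\xi)=(w_+(\xi),h_+(\xi))$. By Remark 1.4 c) the system
$$P+Q^*(\tilde P)=e^{2\pi i}w_+(\xi),\qquad \tilde P+Q(P)=e^{-2\pi i}w_+^*(\xi)$$
has an admissible solution $P(\xi),\tilde P(\xi)$. For $\xi>0$ we have $\tilde P=\bar P$ by uniqueness, and so
$$G(w_+(\xi))=-i\big(H(P(\xi))-H^*(\tilde P(\xi))\big)-h_+(\xi).$$
The right-hand side belongs to $\mathcal Q$, and Remark 1.4 a) applies. The other side is treated in the same way. This proves the Claim.

By the Claim, each zero arc of $G$ is, near the vertex, either contained in $\Delta$ or disjoint from it. An arc contained in $\Delta$ gives arcs $c_1,c_2$ as above. By transversality the seam of the surgery is then a crease, contradicting Remark 2.3.

So $G$ has no zeros in $\Delta\setminus\{0\}$ near $0$, and $X$ is injective there. Finally, the zeros of $\operatorname{Im}(ce^{i\lambda\vartheta})$ have spacing $\pi/\lambda<\pi$, and none lies in $(0,(\beta-2)\pi)$. Hence $\beta<3$. □

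## 4. Proof of Theorem C

We show that $\mathcal M$ is an analytic set, and that an analytic arc in $\mathcal M$ never turns back.

Fix $X_0\in\mathcal M$, and let $e^{i\theta_j^0}$ be the preimages of the vertices $A_j$. For $\theta=(\theta_j)$ near $\theta^0$ put
$$\Psi_\theta(\zeta):=\zeta\exp\Big(i\sum_j(\theta_j-\theta_j^0)\chi_j(\zeta)\Big),$$
where $\chi_j$ is a cut-off function equal to $1$ near $e^{i\theta_j^0}$. A disc $X$ whose vertices have preimages $e^{i\theta_j}$ is represented by the pair $(\theta,X\circ\Psi_\theta)$, and we denote $X\circ\Psi_\theta$ again by $X$. Near the vertices $\Psi_\theta$ is a rotation, so the local coordinates $z$ remain conformal.

Let $\mathcal E$ be the affine Hilbert space of maps which are of class $H^3$ away from the points $e^{i\theta_j^0}$ and lie in $A_j+\mathcal H$ near them. By Remark 2.2 c) and $\varepsilon<\kappa$, uniform convergence in $\mathcal M$ implies convergence of $(\theta,X)$ in these spaces.

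**PROPOSITION 4.1**

*Near $X_0$ the set $\mathcal M$ is a real analytic subset of a finite dimensional analytic manifold of pairs $(\theta,X)$.*

*Proof*

Consider the following equations for $(\theta,X)$:

- $X$ is harmonic for the conformal structure pulled back by $\Psi_\theta$;
- on each boundary arc, $X$ satisfies two analytic equations defining the prolonged edge;
- the conormal derivative of $X$ is orthogonal to that edge.

They define an analytic map between weighted Sobolev spaces.

Its linearization in $X$ is the Laplace operator with Dirichlet conditions on the two components normal to $\Gamma$ and, up to a lower order term, a Neumann condition on the tangential component. In the coordinate $\log z$ its coefficients converge at each vertex, by (2.1). Such an elliptic problem is Fredholm provided the weight is not the real part of an exponent of the limit problem (Kondrat'ev [14]; see [17, Chapters 3 and 4]). Here the limit problem is that of two straight edges. Its exponents lie in $\mathbb Z+\{0,\pm\gamma\}$, so the condition holds.

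By Lyapunov–Schmidt reduction the solutions form a real analytic subset of a finite dimensional manifold. We add the analytic condition that $X$ is weakly conformal and call the resulting set $\mathcal Z$. It contains all members of $\mathcal M$ near $X_0$. The first variation of the energy vanishes along arcs in $\mathcal Z$. Hence all members of $\mathcal Z$ near $X_0$ have area $a(\Gamma)$, and such a member lies in $\mathcal M$ exactly when its boundary values are monotone.

By Theorem 3.2, $X_0$ has no boundary branch points. So monotonicity is automatic except near the vertices with $\gamma<1$. There we use (2.3). Note that a simple zero $z_1\ne0$ of $p$ or $q$ is a common zero of $p,q,k$, because $pq=zk^2$. It gives a branch point, and so it cannot occur for a member of $\mathcal M$. There are three possibilities for the angle of $X_0$.

- $\beta=\gamma$. Then $p>0$ near $0$ for all nearby $X$, and we impose no condition.
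- $\beta=2-\gamma$. Then $q$ has exactly one zero near $0$. Members of $\mathcal M$ satisfy $q(0)=0$.
- $\beta=2+\gamma$. Then $p$ has exactly two zeros near $0$. For members of $\mathcal M$ they coincide, so the discriminant of the Weierstrass polynomial of $p$ vanishes.

These conditions are analytic by Proposition 2.5 a). Conversely, each of them, together with $pq=zk^2$, gives $p\ge0$ and $xq\ge0$ on the real axis. So they cut out $\mathcal M$ from $\mathcal Z$. □

From now on let $(X_t)_{|t|<t_0}$ be a nonconstant analytic arc in $\mathcal M$ through $X_0$. We decrease $t_0$ when necessary. Let $N_t$ be the unit normal, and let
$$u(\cdot,t):=\partial_tX_t\cdot N_t$$
be the normal velocity.

**LEMMA 4.2**

a) *There is $m\ge0$ such that $u/t^m$ extends to a continuous function without zeros on $B\times(-t_0,t_0)$.*

b) *For $t\ne0$ the angle of $X_t$ at each vertex equals the angle of $\Gamma$.*

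*Proof*

For each $t$ the function $u(\cdot,t)$ solves the Jacobi equation $\Delta u+|\nabla N_t|^2u=0$ and vanishes on the edges. Near a vertex we have $|\nabla N_t|\le C/|z|$, by Theorem 3.1 and (2.4), and hence $|u|+|z||\nabla u|\le C|z|^\varepsilon$.

Since $X_t$ minimizes area, the form $\int|\nabla v|^2-|\nabla N_t|^2v^2$ is nonnegative on test functions. By the estimates above it can be evaluated at $u$ and $|u|$, and it vanishes there. So $|u|$ solves the Jacobi equation as well. By the strong maximum principle, $u(\cdot,t)$ either vanishes identically or has no zeros in $B$.

The orders of $p_t$ and $q_t$ at $0$ are constant for small $t\ne0$. If $\pi\beta$ is the resulting angle, Proposition 2.5 gives
$$\partial_tX_t=O(|z|^\beta)\qquad\text{for fixed }t\ne0. \tag{4.1}$$

Suppose that $u$ vanishes identically. Then the $t$-derivative of the conformal maps $X_t\circ\Psi_{\theta(t)}^{-1}$ is the image of a vector field on the disc. This field is holomorphic and tangent to the circle. By (4.1) it equals $-\theta_j'(t)+O(|z|)$ in the local coordinate at the $j$-th vertex. By reflection it is holomorphic on the sphere. It vanishes at the three prescribed points, so it is zero. Thus the arc is constant, a contradiction.

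Now let $t^mu_m$ be the first nonzero term of the Taylor series of $u$ in $t$. Then $u_m$ solves the Jacobi equation of $X_0$ and does not change sign. So it has no zeros in $B$, and a) follows.

For $t\ne0$ the function $|u|$ is positive and superharmonic. So it is bounded below by a positive multiple of the distance to the circle. With (4.1) this gives $\beta\le1$, which is b). □

**PROPOSITION 4.3**

*There is $\delta>0$ such that, for all small $|t|$, the map $X_t$ is injective on every subset of $\overline B$ of diameter at most $\delta$.*

*Proof*

Away from the vertices with $\gamma<1$, the maps $X_t$ converge in $C^1$ to an immersion. So consider a vertex with $\gamma<1$, placed at the origin. By the proof of Proposition 4.1 we can write
$$p_t=a_t^2,\qquad q_t=zb_t^2,\qquad k_t=a_tb_t,$$
with $a_t(z)$ and $b_t(z)$ real analytic in $(z,t)$.

We use blow-ups. Let $t\to0$ and $r\to0$ along a sequence. Suppose that the pair
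$$\big(r^{(\gamma-1)/2}a_t(rz),\ r^{(1-\gamma)/2}b_t(rz)\big),$$
divided by suitable positive numbers, converges to $(a,b)\neq(0,0)$. Since $M=I+O(|z|^\varepsilon)$ uniformly in $t$, suitable dilations of $X_t(rz)$ converge to
$$Y=\operatorname{Re}\int_0^z[z^{\gamma-1}a^2,\ z^{1-\gamma}b^2,\ ab].$$
The convergence is locally uniform on the closed upper half plane, and it is $C^1$ away from $0$.

**Case 1:** $X_0$ has $\beta=\gamma$ or $\beta=2-\gamma$.

Then $a_0(0)\ne0$ or $b_0(0)\ne0$. In every blow-up, after passing to a subsequence, $a$ and $b$ are real constants. Thus
$$Y(z)=\Big(\frac{a^2}{\gamma}z^\gamma+\frac{b^2}{2-\gamma}\bar z^{\,2-\gamma},\ 2ab\operatorname{Im}z\Big).$$
This map is an immersion away from $0$. It is also injective. For $ab=0$ this is clear. For $ab\neq0$ the height determines $\operatorname{Im}z$, and the $x$-derivative of the first component is a positive multiple of $e^{-i(1-\gamma)\arg z}$. Its direction stays in an angle smaller than $\pi$, so the first component is injective on horizontal lines.

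Suppose that $X_{t_n}(z_n)=X_{t_n}(z_n')$ with $z_n\ne z_n'$, $|z_n'|\le|z_n|\to0$ and $t_n\to0$. Blowing up with $r=|z_n|$ contradicts these two properties of $Y$.

**Case 2:** $X_0$ has $\beta=2+\gamma$.

Here $a_t=(z-z_1(t))\cdot(\text{unit})$ with $z_1(0)=0$, and $b_0(0)=0$. By Lemma 4.2 b), $z_1(t)\ne0$ for $t\ne0$. We treat $t>0$; negative $t$ are handled in the same way.

**Claim 1:** $b_t(0)=o(|z_1(t)|^\gamma)$.

Otherwise $b_t(0)$ has finite order $\nu$ in $t$, and $r:=t^{\nu/\gamma}$ satisfies $|z_1(t)|\le Cr$. Write $X_t(z)=r^\beta Y_t(z/r)$. Then $Y_t$ tends to the limit $Y$ belonging to $a=a_1z-a_2$ and a constant $b$, where $a_1b\ne0$.

The coefficients of the rescaled $a_t,b_t$ are convergent series in nonnegative powers of $t$. With Proposition 2.5 a) it follows that $t\partial_tY_t\to0$ locally uniformly in the open half plane. Hence
$$t\,r^{-\beta}u(rz,t)\longrightarrow\frac{\beta\nu}{\gamma}\,Y\cdot N_Y .$$
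By Lemma 4.2 a), $Y\cdot N_Y$ does not change sign.

However, as $z\to\infty$ the horizontal part of $Y$ is asymptotic to $a_1^2z^\beta/\beta$, and the height is $a_1b\operatorname{Im}z^2+O(|z|)$. So, with the upward normal,
$$Y\cdot N_Y=(1-2/\beta)\,a_1b\operatorname{Im}z^2+o(|z|^2).$$
This changes sign, and Claim 1 is proved.

Fix a half disc $B^+=B^+(\delta)$ on which $X_0$ is an injective multivalued graph. Orient the normal upward there.

**Claim 2:** For small $t>0$ the vertical axis has exactly one preimage under $X_t$ in $B^+\setminus\{0\}$. It is an interior point, and the normal there has positive vertical component.

By Claim 1 and $r^{1-\gamma}|z_1|^\gamma\le r+|z_1|$, every blow-up has $b=0$ and $a=a_1z-a_2$. So it is the planar map
$$z\mapsto z^\gamma\Big(\frac{a_1^2z^2}{\gamma+2}-\frac{2a_1a_2z}{\gamma+1}+\frac{a_2^2}{\gamma}\Big).$$
If $r/|z_1|$ tends to $0$ or $\infty$, then $a_1a_2=0$ and this map has no zero besides $0$. If $r=|z_1|$, then $a_1a_2\ne0$ and the quadratic factor has negative discriminant. It then has exactly one zero in the closed upper half plane, which is interior and simple. Claim 2 follows from $C^1$-convergence.

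Fix a small $t_*>0$, and then a small $r_0>0$. Let $\Delta$ be the closed curvilinear sector of angle $\pi\gamma$ in $\{|w|\le r_0\}$ between the projections of the two edges. Over $\{|w|\le r_0\}$ we have the following picture.

- $X_0(B^+)$ has one sheet outside $\Delta$ and two sheets over $\Delta$. By Theorem 3.2 their heights satisfy $h_U>h_L$ on $\Delta\setminus\{0\}$. The upper sheet ends at one edge $e$, and the lower sheet at the other edge $e'$.
- By Claim 2 and Lemma 4.2 b), $X_{t_*}(B^+)$ consists of a graph $S$ over the whole disc and a graph $\Sigma$ over $\Delta$. The graph $\Sigma$ has height $h_\Sigma$ and ends at both edges. Both graphs have upward normal.
- No $X_t$ with $0\le t\le t_*$ maps a point of the semicircle of $B^+$ there.

After reflecting in the horizontal plane we may assume that $u<0$ for $t>0$. Let $B^\circ$ be the interior of $B^+$, and consider
$$\Phi\colon B^\circ\times[0,t_*]\to\mathbb R^3,\qquad \Phi(z,t):=X_t(z).$$
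By Lemma 4.2 a), $\Phi$ is a local diffeomorphism for $t>0$. Near $t=0$ it is locally a homeomorphism onto a one-sided neighbourhood below $X_0$. Near $t=t_*$, over $\{|w|\le r_0\}$, its local images lie above $X_{t_*}$.

Vertical lines over $\{|w|\le r_0\}$ therefore lift uniquely under $\Phi$. A lift can only end at $t=0$ going up, at $t=t_*$ going down, or where the line meets $\Gamma$. So over a point $w$ off the projected edges, the preimage of the vertical line consists of disjoint segments. There is one for each sheet of $X_0$, and it runs from that sheet down to $X_{t_*}$. Over the interior of $\Delta$ we call them the upper and the lower lift.

Over the projection of $e$, the lower sheet lies strictly below $e$. So the lower lift exists there too. It ends at an interior point, hence on $S$. Its end point depends continuously on $w$, so all lower lifts end on $S$. Consequently all upper lifts end on $\Sigma$.

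**Claim 3:** There is $t_1>0$ such that all points with $t<t_1$ on the upper lift over $w$ have height at least $h_L(w)$.

Choose $t_1<t_*$ so small that, for $t\le t_1$, the two sheets of $X_t$ over the arc $\Delta\cap\{|w|=r_0\}$ are $C^1$-close to those of $X_0$ and the upper one stays above $h_L$. Then the claim holds over this arc.

For $\eta>0$ let
$$K:=\{w\in\Delta\mid h_\Sigma(w)\le h_L(w)-\eta\}.$$
On the two sides of $\Delta$ we have $h_\Sigma\ge h_L$, so the compact set $K$ does not meet them. For $w\in K$ the upper lift passes through the height $h_L(w)-\eta$ at a time $\tau(w)\in(0,t_*]$. The function $\tau$ is continuous. We have to show that $\tau\ge t_1$.

Suppose that its minimum $\tau_0$ is less than $t_1$. A minimum point is not on the arc $|w|=r_0$. It is an interior point of $K$, since $\tau_0<t_*$. There the minimal graph $h_L-\eta$ touches the minimal surface $X_{\tau_0}$ from one side. By the strong maximum principle they coincide nearby. So $\{\tau=\tau_0\}$ is a nonempty compact open subset of the plane, which is impossible. This proves Claim 3.

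Points with $t>0$ on the lower lift have height less than $h_L$. So by Claim 3, $\Phi$ is injective on the part of $B^\circ\times(0,t_1)$ lying over $\{|w|<r_0\}$ off the projected edges. Since $\Phi$ is open, it is injective over all of $\{|w|<r_0\}$.

Also, no point of this part is mapped to a boundary value $X_t(x)$. Otherwise a neighbourhood of it would cover $X_t(z)$ for interior points $z$ close to $x$, contradicting injectivity. Hence for $0<t<t_1$ the map $X_t$ is injective on a half disc of fixed radius. □

The next lemma is the exchange argument of Meeks–Yau [16], applied near the diagonal.

**LEMMA 4.4**

*There is $\delta>0$ with the following property. If $|t|,|t'|$ are small and $X_t(\zeta)=X_{t'}(\zeta')$ for some $\zeta,\zeta'\in B$ with $|\zeta-\zeta'|\le\delta$, then $X_t=X_{t'}$.*

*Proof*

Let $2\delta$ be the constant of Proposition 4.3, and put
$$J:=\{(\zeta,\zeta')\in\overline B\times\overline B\mid X_t(\zeta)=X_{t'}(\zeta'),\ |\zeta-\zeta'|\le\delta\}.$$
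For small $t,t'$ we have $|\zeta-\zeta'|<\delta/2$ on $J$. Both projections of $J$ are injective. Each boundary point has a partner on the boundary, so it has no other partner. Thus $J$ is the union of the boundary correspondence and a set $J^\circ\subset B\times B$, which is nonempty by assumption.

Suppose that the two surfaces coincide near a point of $J^\circ$. By analytic continuation $J$ is then the graph of a conformal automorphism. This fixes the three prescribed points, so $X_t=X_{t'}$.

Otherwise $J^\circ$ is a locally finite graph without end points, and the surfaces are transversal along it except at isolated points. So $J^\circ$ contains a simple closed curve or a properly embedded line. Near the interior of an edge, $J$ is a finite graph by Remark 2.2 b). Hence each end of such a line converges to a boundary point.

In either case we obtain Jordan domains $U,U'\subset B$ whose boundaries correspond under $J$ and contain an arc of $J^\circ$. Exchange $X_t|_U$ and $X_{t'}|_{U'}$. This gives two discs spanning $\Gamma$, of total area $2a(\Gamma)$. Both have a crease, contradicting Remark 2.3. □

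We can now prove Theorem C.

**THEOREM 4.5**

*The set $\mathcal M$ is finite.*

*Proof*

Suppose not. Then the non-isolated points of $\mathcal M$ form a nonempty compact set. Let $X_0$ be a point of this set at which the volume
$$V(X):=\frac13\int_BX\cdot(X_x\times X_y)$$
is maximal.

By Proposition 4.1 and the curve selection lemma there is a nonconstant analytic arc $(X_t)$ in $\mathcal M$ through $X_0$. We may assume that it is injective. Indeed, after reparametrization one of its coordinates is a constant plus $\pm t^d$. If the arc is not injective near $0$, it is therefore even in $t$. We then use $t^2$ as a new parameter; the new arc lies in $\mathcal M$ for both signs of the parameter, by analyticity. This halves $d$, so the process stops.

On the edges $\partial_tX_t$ is tangent to $\Gamma$, and at the vertices it is $O(|z|^\varepsilon)$. Hence no boundary terms occur, and
$$\frac{d}{dt}V(X_t)=\int_Bu(\cdot,t)\,dA_t .$$
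By Lemma 4.2 a) this is $t^m$ times a function of constant sign. All $X_t$ are non-isolated in $\mathcal M$, so $V(X_t)$ has a maximum at $t=0$. Thus $m$ is odd.

Take a short normal segment through $X_0(0)$. The point at which the nearby sheet of $X_t$ meets it has velocity $t^m$ times a nonvanishing function. As $m$ is odd, this point lies on the same side of $X_0(0)$ for both signs of $t$. So for each small $t>0$ there is a small $t'<0$ for which $X_t$ and $X_{t'}$ meet the segment at the same point.

Lemma 4.4 gives $X_t=X_{t'}$. This contradicts the injectivity of the arc. □
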